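\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MUG}{MU^{((G))}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\numberwithin{equation}{section}

\begin{document}
\title{Inertia Groups and the Splitting of the Kervaire--Milnor Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
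\maketitle

\begin{abstract}
We study whether the homotopy spheres that bound parallelizable manifolds form a direct summand of the group $\Theta_n$. Brumfiel proved this for $n\neq 2^k-3$. We prove it for $n=2^k-3$ with $k\geq 13$, which leaves only five dimensions undecided. We express the problem through the concordance inertia group of a Klein bottle, and solve it by showing that the Kervaire classes $h_j^2$ with $j\geq 12$ do not survive even in the Adams spectral sequence of the mod $2$ Moore spectrum.
\end{abstract}

\section{Introduction}

The homotopy spheres of dimension $n\geq 5$ form a finite abelian group $\Theta_n$. Kervaire and Milnor \cite{KM63} described it as an extension
\begin{equation}\label{KM}
0\to bP_{n+1}\to \Theta_n\to \Theta_n/bP_{n+1}\to 0 .
\end{equation}
The subgroup is cyclic, and for odd $n$ the quotient is the cokernel of the $J$-homomorphism. To read off the group $\Theta_n$ from the stable homotopy groups of spheres, one must therefore know whether \eqref{KM} splits.

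For even $n$ the subgroup is zero. Brumfiel \cite{Bru68,Bru69,Bru70} constructed a splitting for every odd $n$ that is not of the form $2^k-3$. For $n=2^k-3$, the group $bP_{n+1}$ is generated by the Kervaire sphere $\Sigma_K$. This sphere is standard for $k\leq 7$ \cite{Bro69,MT67,BJM84,LWX24}, and has order two for $k\geq 8$ by the theorem of Hill, Hopkins and Ravenel \cite{HHR16}. What remains of the extension problem is the question whether, for $k\geq 8$, the Kervaire sphere can be written as $\Sigma\#\Sigma$. To our knowledge this has not been decided for any such $k$.

We treat it as a question about inertia groups. Basu and Kasilingam \cite{BK17}, building on \cite{AF04}, compute concordance inertia groups of quaternionic projective spaces by moving from $Top/O$ to $F/O$, and from there to stable cohomotopy, where the attaching map of the top cell decides the answer. (For other stable homotopy computations of inertia groups and smooth structures see \cite{CN20,SZ22,HKX26}.) A similar passage to stable cohomotopy appears below for the Klein bottle $K^n$, whose top cell is stably attached by a map of degree two.

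\begin{thma}
\begin{itemize}
\item[(a)] Let $n=2^k-3$ with $k\geq 13$. Then $\Sigma_K\notin I_c(K^n)=2\Theta_n$, and $\Theta_n\cong \Z/2\oplus\coker J_n$.
\item[(b)] The sequence \eqref{KM} splits for all $n\geq 5$, except possibly for
$$n=253,\ 509,\ 1021,\ 2045,\ 4093.$$
\end{itemize}
\end{thma}
(cf. Theorem \ref{split} and Corollary \ref{all}).

We do not settle these five dimensions. Remark \ref{five} explains what is missing. The homotopy-theoretic statement behind Theorem A is a Kervaire invariant theorem with mod $2$ coefficients.

\begin{thmb}
For $k\geq 13$, every element of $\pi_{2^k-2}(S^0/2)$ has Adams filtration at least $3$. In particular, $h_{k-1}^2$ supports a differential in the Adams spectral sequence of $S^0/2$.
\end{thmb}
(cf. Theorem \ref{moore}).

The proof follows the plan of \cite{HHR16}, which goes back to \cite{Rav78}, and uses the gap and periodicity theorems proved there. Their detection theorem does not carry over, for two reasons.

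First, they detect $h_j^2$ in the cohomology of a cyclic group, by a class that vanishes mod $2$. We replace the cyclic group by $C_{16}\rtimes\Z$, where $\Z$ acts by inversion. The class is then non-zero mod $2$, and the gap is just wide enough to accommodate both the factor $\Z$ and the coefficients.

Second, they use Shimomura's basis \cite{Shi81} for the Adams--Novikov $2$-line of the sphere. The $2$-line of $S^0/2$ also involves the $3$-line of the sphere. In place of a basis we prove a vanishing theorem, by means of a Koszul complex.

\subsection{Organisation}
Section \ref{iner} reduces Theorem A to Theorem B. Section \ref{van} contains the algebraic vanishing theorem. Section \ref{gap} constructs a spectrum with a gap in its mod $2$ homotopy, and Section \ref{fin} combines these results.

\subsection{Notation}
As in \cite{BK17}, $F$ is the stable monoid of self-equivalences of spheres, $SF$ is its identity component, and $F/O$, $F/Top$, $Top/O$ are the usual infinite loop spaces \cite{MM79}. We write $Z/2$ for the smash product of a spectrum $Z$ with $S^0/2=S^0\cup_2e^1$. Throughout,
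$$n=2^k-3,\qquad m=2^k-2,\qquad w=2^{k-1},\qquad k\geq 3.$$
From Section \ref{van} on, all spectra are localized at $2$, and the \emph{weight} of a class is half its degree.

\section{Inertia groups of Klein bottles}\label{iner}

In this section we show that halving the Kervaire sphere produces an element of low Adams filtration in $\pi_m(S^0/2)$. We first fix the manifolds involved.

\begin{definition}
\begin{itemize}
\item[(a)] Let $M$ be a closed smooth manifold of dimension $d\geq 5$, and let $f_M:M\to S^d$ collapse the complement of an oriented disc. The \emph{concordance inertia group} $I_c(M)$ is the kernel of $f_M^*:\Theta_d\cong[S^d,Top/O]\to[M,Top/O]$.
\item[(b)] The \emph{Klein bottle} $K^d$ is the non-orientable linear $S^{d-1}$-bundle over $S^1$.
\end{itemize}
\end{definition}

By smoothing theory \cite{KS77}, $\Sigma\in I_c(M)$ exactly when the smooth structure of $M\#\Sigma$ is concordant to that of $M$. Collapsing a section of the Klein bottle gives a map
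$$\phi:K^d\to Y^d=S^{d-1}\cup_2e^d,$$
and $f_{K^d}$ is the composite of $\phi$ with the pinch map $p:Y^d\to S^d$.

\begin{lemma}\label{klein}
For $d\geq5$ we have $I_c(K^d)=2\Theta_d$.
\end{lemma}
\begin{proof}
The section is a retract of $K^d$, so $\phi$ has a stable right inverse. Since $Top/O$ is an infinite loop space, $\phi^*$ is injective on $[Y^d,Top/O]$. The cofibre sequence $Y^d\xrightarrow{p}S^d\xrightarrow{2}S^d$ shows that the kernel of $p^*$ is $2\Theta_d$.
\end{proof}

Put $l=m/2$ and $L=K(\Z/2,l+1)$. Let $X$ be the Thom spectrum over the homotopy fibre of the Wu class $BO\to L$. Its homotopy groups are the bordism groups of Wu-oriented manifolds, and every $m$-manifold admits a Wu orientation. We use two classical facts about the Kervaire surgery obstruction $s(N'\to N)\in\Z/2$ of a normal map of closed $m$-manifolds, which need not be orientable.
\begin{itemize}
\item[(K1)] The obstruction depends only on the class of the normal map in $[N,F/Top]$. It equals $1$ on $\kappa\circ f_N$, where $\kappa$ generates $\pi_m(F/Top)\cong\Z/2$. This follows from Sullivan's formula (\cite{BMM73}, \cite[Chapter 4]{MM79}).
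\item[(K2)] There is a homomorphism $\pi_m X\to\Z/8$ that takes $[N']-[N]$ to $4s(N'\to N)$, whenever $N'$ carries the Wu orientation pulled back from $N$ \cite{Bro69,Bro72}.
\end{itemize}
The next lemma is essentially due to Browder \cite{Bro69}.

\begin{lemma}\label{wu}
An element of $\pi_mX$ of Adams filtration at least $3$ is zero.
\end{lemma}
\begin{proof}
The fibre of the Wu fibration over a point of $BO$ is a space of paths in $L$ with fixed endpoints. Its suspension spectrum is the totalization of the cobar construction $\Sigma^\infty_+L^{\times\bullet}$, by convergence of the Eilenberg--Moore spectral sequence \cite{Bou87}. The $s$-th layer of the tower is $\Sigma^{-s}L^{\wedge s}$, which is $(sl-1)$-connected. So the map to $\Tot_2$ has $(3l-1)$-connected fibre.

Passing to Thom spectra over $BO$ gives a map $X\to X_2$ with $(3l-1)$-connected fibre, where $X_2$ has the three layers $\Sigma^{-s}MO\wedge L^{\wedge s}$, $s=0,1,2$. This map is injective on $\pi_m$. Each layer is a wedge of suspensions of $H\F_2$. Hence a map to $X_2$ is null if it is a composite of three maps that vanish in mod $2$ cohomology.
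\end{proof}

\begin{theorem}\label{reduce}
If $\Sigma_K\in I_c(K^n)$, then $\pi_m(S^0/2)$ contains an element of Adams filtration at most $2$.
\end{theorem}
\begin{proof}
Consider the fibre sequence $F/O\to F/Top\to B(Top/O)$. The second map takes $\kappa$ to $\Sigma_K\in\Theta_n=\pi_mB(Top/O)$. By Lemma \ref{klein} this element is divisible by $2$, so it is killed by the pinch map $p:Y^m\to S^m$. Hence $\kappa\circ p$ lifts to $F/O$. As $m\equiv 6\pmod 8$, both $\pi_{m-1}BSO$ and $\pi_mBSO$ vanish, so it lifts further to a map $f:Y^m\to SF$. Write $f=1+\theta$, where $\theta$ is a stable cohomotopy class of $Y^m$. By duality we regard $\theta$ as an element of $\pi_m(S^0/2)$.

Let $N=K^m$. The map $f\circ\phi$ determines a normal map $N'\to N$, covered by a map of stable normal bundles $\nu_{N'}\to\nu_N$. Its class in $[N,F/Top]$ is $\kappa\circ f_N$, so its surgery obstruction is $1$ by (K1). Under Atiyah duality $\pi_m(N^{\nu})\cong\pi^0_s(N_+)$, the difference $[N']-[N]$ corresponds to $\pm\phi^*\theta$.

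The dual of $\phi$ and a Wu orientation of $N$ give maps $S^0/2\to N^\nu\to X$. By (K2), their composite takes $\theta$ to a non-zero element. Maps do not lower Adams filtration, so Lemma \ref{wu} completes the proof.
\end{proof}

\section{A vanishing range in the algebraic Novikov spectral sequence}\label{van}

Let $C$ be the normalized cobar complex of $BP_*BP$ with coefficients in $BP_*/2$, so that $H^*(C)$ is the Adams--Novikov $E_2$-term of $S^0/2$. The group $C^s$ is a free module over $\F_2[v_1,v_2,\dots]$ on the symbols $[t^{E_1}|\cdots|t^{E_s}]$.

We filter $C$ by powers of the invariant ideal $I=(v_1,v_2,\dots)$. By \cite[\S4.3, \S4.4]{Rav04}, $I^dC/I^{d+1}C$ is the cobar complex of the Hopf algebra $P=\F_2[t_1,t_2,\dots]$ with coefficients in $Q^d$. Here $Q^d$ is the part of polynomial degree $d$ in $Q=\F_2[q_1,q_2,\dots]$, both $t_i$ and $q_i$ have weight $2^i-1$, and, with $t_0=1$,
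$$\Delta t_i=\sum_{j=0}^i t_j\otimes t_{i-j}^{2^j},\qquad \psi(q_i)=\sum_{j=1}^i q_j\otimes t_{i-j}^{2^j}.$$
We write $H^*(P;-)$ for comodule cohomology.

\begin{theorem}\label{vanish}
Let $w\geq 64$ be a power of $2$ and let $0<d<w/32$. Then $H^2(P;Q^d)$ is zero in weight $w$.
\end{theorem}

\begin{proof}
Write $w=4u$ and $u=2^R$, so that $d<2^{R-3}$. We first simplify the Hopf algebra by a filtration in the style of May. We then eliminate $q_4,q_5,\dots$ with a Koszul complex, and finally compare weights.

\medskip\noindent\emph{Step 1: the filtration.} Put $S=\F_2[q_1,q_2,q_3]$ and
$$\tau_{b,a}=t_{b-a}^{2^a}\quad(0\leq a<b),\qquad y_{b,e}=q_{b-e}^{2^e}\quad(e\geq0,\ b\geq e+4).$$
These have weights $2^b-2^a$ and $2^b-2^e$. With $\tau_{b,b}=1$, we have
\begin{equation}\label{coact}
\Delta\tau_{b,a}=\sum_{c=a}^b\tau_{c,a}\otimes\tau_{b,c},\qquad
\psi(y_{b,e})=\sum_{i=1}^3q_i^{2^e}\otimes\tau_{b,e+i}+\sum_{c=e+4}^by_{c,e}\otimes\tau_{b,c}.
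\end{equation}
Let $P'=\F_2[t_1^u,t_2^u,\dots]$ be the sub-Hopf algebra generated by the $\tau_{b,a}$ with $a\geq R$. Then $P$ is free over $P'$ on the squarefree monomials in the $\tau_{b,a}$ with $a<R$. Likewise $Q$ is free over $S$ on the squarefree monomials in the $y_{b,e}$. Only those $y_{b,e}$ with $e\leq R-4$ occur in $Q^d$, and we consider no others. In particular $e+i<R$ in the first sum for $\psi(y_{b,e})$.

Define $g(b)=3^b$ for $b\leq R$, and $g(b)=3^R(3\cdot2^{b-R}-2)$ for $b\geq R$. We assign an \emph{order} to the generators as follows:
\begin{itemize}
\item $y_{b,e}$, and $\tau_{b,a}$ with $a<R$, have order $g(b)$;
\item $\tau_{b,a}$ with $a\geq R$ has order $g(b)-g(a)$, which is a fixed multiple of its weight;
\item $q_1,q_2,q_3$ have order $0$.
\end{itemize}
Order is extended additively to the monomial bases above, and defines decreasing filtrations.

We have $\tau_{b,a}^2=\tau_{b+1,a+1}$ and $y_{b,e}^2=y_{b+1,e+1}$. Also $g(b+1)>2g(b)$ for all $b$, and $g(b+1)-g(R)>2g(b)$ for $b\geq R$. So the filtrations are multiplicative, and the generators of order $g(b)$ in the first item have square zero in the associated graded.

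For such a generator, a term of \eqref{coact} indexed by $c<b$ (and with $c>a$) has order $g(b)$ if $c\geq R$, and the larger order $g(c)+g(b)$ if $c<R$. The terms $q_i^{2^e}\otimes\tau_{b,e+i}$ have order $g(b)$. The coproduct of $P'$ preserves order, and the reduced coaction on $S$ raises it. Thus $\Delta$ and $\psi$ respect the filtrations. Everything is finite-dimensional in each weight, so it suffices to prove that $H^2(\gr P;\gr Q^d)$ vanishes in weight $w$.

Let $W$ be the span of the $\tau_{b,a}$ with $a<R$, and $U$ the span of the $y_{b,e}$. We have shown that $\gr P=P'\otimes\Lambda(W)$, and that $\gr Q^d$ is the degree $d$ part of $S\otimes\Lambda(U)$. Moreover $\gr P$ is a split extension of $P'$ and the primitively generated Hopf algebra $\Lambda(W)$.

Let $V$ be the $P'$-comodule with basis $z_b$ of weight $2^b$, for $b\geq R$, and coaction $z_b\mapsto\sum_{c=R}^bz_c\otimes\tau_{b,c}$. By \eqref{coact}, as $P'$-comodules,
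$$W=W_0\oplus(W_1\otimes V),\qquad U=U_0\oplus(U_1\otimes V).$$
Here $W_0$ and $U_0$ are spanned by the generators with $b<R$. The space $W_1$ has a basis indexed by $a<R$, of weights $-2^a$, and $U_1$ has a basis indexed by $e\leq R-4$. The coaction on $W_0,W_1,U_0,U_1$ and $S$ is trivial. There is a Cartan--Eilenberg spectral sequence
\begin{equation}\label{CE}
E_2^{r,s}=H^r\big(P';H^s(\Lambda(W);\gr Q^d)\big)\Longrightarrow H^{r+s}(\gr P;\gr Q^d).
\end{equation}

\medskip\noindent\emph{Step 2: the Koszul complex.} The Koszul resolution for an exterior algebra is natural in $W$. So the inner cohomology in \eqref{CE} is computed, with its $P'$-coaction, by the degree $d$ part of the complex
$$S\otimes\Lambda(U)\otimes\Sym(W),\qquad \partial y_{b,e}=q_1^{2^e}\tau_{b,e+1}+q_2^{2^e}\tau_{b,e+2}+q_3^{2^e}\tau_{b,e+3}.$$
The differential is an $S$-linear derivation, and the cohomological degree is the degree in $W$. Let $E$ be the cokernel of $\partial:S\otimes U\to S\otimes W$. The formula for $\partial$ shows that $E=E_0\oplus(E_1\otimes V)$, where $E_i$ is a quotient of $S\otimes W_i$. We claim that
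\begin{equation}\label{kos}
H^s(\Lambda(W);\gr Q^d)=(\Sym_S^sE)^d\qquad\text{for } s\leq2 .
\end{equation}

Let $\mathfrak p$ be a prime of $S$ other than $\mathfrak m=(q_1,q_2,q_3)$, and let $i$ be least with $q_i\notin\mathfrak p$. For each $b$, the coefficients of $\tau_{b,e+i}$ in the $\partial y_{b,e'}$ form a square matrix. Modulo $\mathfrak p$ it is triangular, with diagonal entries $q_i^{2^e}$. Hence, after localizing at $\mathfrak p$, the $\partial y_{b,e}$ are part of a set of polynomial generators of $S_{\mathfrak p}\otimes\Sym(W)$.

The complex is a direct sum over $N\geq 0$ of the complexes
$$A^0\to A^1\to\cdots\to A^N,\qquad A^s=S\otimes\Lambda^{N-s}U\otimes\Sym^sW .$$
Their top cohomology is $\Sym^N_SE$. By the preceding paragraph, $H^s(A)$ is $\mathfrak m$-power torsion for $s<N$.

We now argue as in the acyclicity lemma of \cite{PS73}. Let $s\leq2$ and $s<N$, and assume inductively that $A$ is exact in degrees below $s$. Then $\coker(A^{s-1}\to A^s)$ has a free resolution of length $s$. It therefore has depth at least $3-s>0$, so it contains no $\mathfrak m$-power torsion. It contains $H^s(A)$, which must then vanish. This proves \eqref{kos}.

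\medskip\noindent\emph{Step 3: weights.} The weights of $S^d$ lie between $d$ and $7d$, hence in the open interval $(0,u)$. Those of $W_0$ lie in $(0,u/2)$, and those of $W_1$ in $[-u/2,0)$. We check that the three terms of \eqref{CE} with $r+s=2$ vanish in weight $4u$.

\emph{The term $E_2^{2,0}$} is $H^2(P';\F_2)\otimes S^d$. None of its weights is divisible by $u$.

\emph{The term $E_2^{1,1}$} is $\big(H^1(P';\F_2)\otimes E_0^d\big)\oplus\big(H^1(P';V)\otimes E_1^d\big)$. The weights of $H^1(P';\F_2)$ are $u,2u,4u,\dots$, and those of $E_0^d$ lie in $(0,3u/2)$. So the first summand is zero in weight $4u$.

The weights of $E_1^d$ lie in $(-u/2,u)$, so for the second summand we need $H^1(P';V)$ only in weight $4u$. Put $s_i=t_i^u$. The $1$-cochains of that weight have the basis $z_R[s_1^3]$, $z_R[s_2]$, $z_{R+1}[s_1^2]$, with coboundaries
$$z_R[s_1|s_1^2]+z_R[s_1^2|s_1],\qquad z_R[s_1|s_1^2],\qquad z_R[s_1|s_1^2].$$
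The only non-zero cocycle is $z_R[s_2]+z_{R+1}[s_1^2]$, and this is the coboundary of $z_{R+2}$.

\emph{The term $E_2^{0,2}$} consists of the primitives in the degree $d$ part of
$$\Sym^2_SE_0\ \oplus\ \big((E_0\otimes_SE_1)\otimes V\big)\ \oplus\ \Sym^2_S(E_1\otimes V).$$
The first summand has weights below $2u$. The primitives of $V$ are spanned by $z_R$, so the primitives of the second summand have weights below $5u/2$.

In the third summand, the factors from $S^d$ and $W_1$ contribute a weight in $(-u,u)$. So in weight $4u$ the two factors from $V$ contribute exactly $4u$, and the element lies in $\Sym_S^2(E_1\otimes z_{R+1})$. The coefficient of $s_1^2$ in its coaction is its image under the isomorphism
$$\Sym_S^2(E_1\otimes z_{R+1})\to\Sym_S^2(E_1\otimes z_R).$$
Hence it is primitive only if it is zero. This completes the proof.
\end{proof}

As $t_1$ is primitive in $BP_*BP$, the cochain $\xi=[t_1^{w/2}|t_1^{w/2}]$ is a cocycle of $C$.

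\begin{corollary}\label{rep}
Let $w\geq64$. Every class in $H^2(C)$ of weight $w$ is represented by a cocycle $\epsilon\xi+x'$, with $\epsilon\in\F_2$ and $x'\in I^{w/32}C\cap(v_1,\dots,v_7)C$.
\end{corollary}
\begin{proof}
Up to regrading, $P$ is the dual Steenrod algebra. So $H^2(P;\F_2)$ is spanned in weight $w$ by the image of $\xi$ \cite{Ada60}. After subtracting a multiple of $\xi$, we may represent the class in $IC$. By Theorem \ref{vanish}, the map $H^2(I^{d+1}C)\to H^2(I^dC)$ is onto in weight $w$ for $0<d<w/32$. We thus obtain a representative $x'\in I^{w/32}C$.

A product of $w/32$ generators $v_i$ with all $i\geq8$ has weight at least $255w/32>w$. Hence every monomial of $x'$ contains some $v_i$ with $i\leq 7$.
\end{proof}

\section{A gap theorem with mod 2 coefficients}\label{gap}

We begin by recalling what we need from \cite{HHR16}. Let $G=C_{16}=\langle\gamma\rangle$, let $\MUG=N_{C_2}^GMU_\R$, and write $\rho_H$ for the real regular representation of $H$.

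For each subgroup $H\neq1$ there are classes $\bar r_i^H\in\pi^{C_2}_{i\rho_{C_2}}\MUG$ \cite[\S5]{HHR16}. Their underlying classes $r_i^H$ are the coefficients of a strict isomorphism $x+\sum r_i^Hx^{i+1}$. It goes from the formal group law of the first factor $MU$ to the $2$-typicalization of the translate of that law by a generator of $H$. Put
$$D=\prod_{1\neq H\subset G}N_{C_2}^G\big(\bar r^H_{2^{16/|H|}-1}\big).$$
The degree of this class is a multiple of $\rho_G$. The following are the Gap, Periodicity and Homotopy Fixed Point Theorems for this group.

\begin{theorem}[{\cite[\S\S8--10]{HHR16}}]\label{hhr}
\begin{itemize}
\item[(i)] For $1\neq H\subset G$, $a\in\Z$ and $-4<i<0$, we have $\pi_i^H(S^{a\rho_H}\wedge\MUG)=0$.
\item[(ii)] For every module $M$ over $D^{-1}\MUG$, the map $M^G\to M^{hG}$ is an equivalence. The groups $\pi_*M^{hG}$ are periodic with period $2|G|\cdot2^{|G|/2}=2^{13}$.
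\end{itemize}
\end{theorem}

\begin{definition}
Let $\Gamma=\langle\gamma,\sigma\mid\gamma^{16}=1,\ \sigma\gamma\sigma^{-1}=\gamma^{-1}\rangle=G\rtimes\Z$. Let
$$T_0=\bigwedge_{\Gamma/C_2}MU_\R$$
be the left Kan extension of $MU_\R$ along $BC_2\to B\Gamma$, formed in $E_\infty$-ring spectra. Let $T$ be the localization of $T_0$ at all $\Gamma$-translates of the underlying class of $D$.
\end{definition}

Thus $T$ is an $E_\infty$-ring with an action of $\Gamma$, and the identity coset gives a ring map $\iota:MU\to T_0\to T$. The ring $\pi_*T_0$ is polynomial over $MU_*$ on generators of even degree. So $\pi_*(T/2)=(\pi_*T)/2$ is concentrated in even degrees.

\begin{theorem}\label{gap2}
If $k\geq13$, then $\pi_m\big((T/2)^{h\Gamma}\big)=0$.
\end{theorem}
\begin{proof}
As a $G$-set, $\Gamma/C_2$ is a union of copies of $G/C_2$ indexed by the powers $\sigma^j$. So the restriction of $T_0$ to $G$ underlies a smash product of copies of $\MUG$. The element $\sigma^j$ identifies the $0$-th copy, twisted by an automorphism of $G$, with the $j$-th copy. Since $\rho_G$ is invariant under automorphisms, $\sigma^jD$ underlies an equivariant class $D_j$ in the $j$-th copy, of the same degree as $D$. Hence $T$, with its $G$-action, underlies the genuine $G$-spectrum
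$$T'=\operatorname*{colim}_N\bigwedge_{|j|\leq N}D_j^{-1}\MUG .$$
This is a module over $D^{-1}\MUG$, and a filtered colimit of spectra of the form $S^{-a\rho_G}\wedge(\MUG)^{\wedge s}$.

By the Real Thom isomorphism, $MU_\R^{\wedge s}$ is the smash product of $MU_\R$ with a wedge of spheres $S^{b\rho_{C_2}}$. The norm of such a wedge is a wedge of cells $G_+\wedge_HS^{b\rho_H}$ with $H\neq1$ \cite[\S4, \S5]{HHR16}. So $(\MUG)^{\wedge s}$ is the smash product of $\MUG$ with a wedge of these cells. Theorem \ref{hhr}(i) now gives $\pi_i^GT'=0$ for $-4<i<0$, and part (ii) gives
$$\pi_i(T^{hG})=0\qquad\text{for } i\equiv-1,-2,-3\pmod{2^{13}}.$$
The spectrum $T^{h\Gamma}$ is the fibre of $\sigma-1$ on $T^{hG}$. Therefore $\pi_i(T^{h\Gamma})=0$ for $i\equiv-2,-3\pmod{2^{13}}$. Since $m\equiv-2\pmod{2^{13}}$, both $\pi_m$ and $\pi_{m-1}$ of $T^{h\Gamma}$ vanish, and the theorem follows.
\end{proof}

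Next we evaluate $\pi_*T$ on a formal group with an action of $\Gamma$. Let $\Phi$ be the $2$-typical Honda formal group law of height $8$ over $\F=\F_{256}$. Its endomorphism ring is the maximal order of the division algebra of invariant $1/8$ over $\Q_2$ \cite[Appendix A2]{Rav04}.

The field $\Q_2(\zeta_{16})$ is totally ramified of degree $8$, so it embeds in this algebra. Then $\zeta=\zeta_{16}$ is a strict automorphism, and $\zeta-1$ is a uniformizer. By the Skolem--Noether theorem, some element conjugates $\zeta$ to $\zeta^{-1}$. Multiplying it by a power of $\zeta-1$ makes it a unit. Its $255$-th power is then strict, and still inverts $\zeta$.

We obtain an action of $\Gamma$ on $\Phi$ by strict automorphisms, with $\gamma$ acting by $\zeta$ and $\gamma^8$ by $[-1]$. A generator of $H\subset G$ differs from $1$ by a unit times the $(16/|H|)$-th power of a uniformizer. It therefore acts by a series
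\begin{equation}\label{lead}
x+c_Hx^{2^{16/|H|}}+\cdots,\qquad c_H\neq0 .
\end{equation}

\begin{lemma}\label{point}
There is a $\Gamma$-invariant ring homomorphism $\varphi:\pi_*T\to\F$ that classifies $\Phi$ on $MU_*$. It takes the strict isomorphisms relating the orientations $\iota$ and $g\iota$, for $g\in\Gamma$, to the above action on $\Phi$.
\end{lemma}
\begin{proof}
A homomorphism out of $\pi_*T_0$ amounts to a family of formal group laws indexed by $\Gamma/C_2$, with compatible strict isomorphisms between them. The generator of $C_2$ contributes the isomorphism $-[-1](x)$, which over $\F$ is $[-1](x)$. We take all the laws to be $\Phi$, and the isomorphisms to be those given by the action of $\Gamma$. This family is invariant under translation, so it defines an invariant homomorphism $\varphi:\pi_*T_0\to\F$.

Since $\Phi$ is already $2$-typical, the $\varphi(r_i^H)$ are the coefficients of the series \eqref{lead}. Hence $\varphi$ is non-zero on each factor of $D$, and on all translates of these factors. So it extends to $\pi_*T$.
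\end{proof}

\section{The splitting}\label{fin}

We now compare the two preceding sections. The map $\iota$ extends to a cosimplicial map from $MU^{\wedge(\bullet+1)}$ to the group cochains $C^\bullet(\Gamma;T)$. As in \cite[\S11]{HHR16}, smashing with $S^0/2$ gives a map from the Adams--Novikov spectral sequence of $S^0/2$ to the homotopy fixed point spectral sequence of $(T/2)^{h\Gamma}$. On $E_2$-terms, followed by $\varphi$, it gives
$$\lambda:H^2(C)\to H^2\big(\Gamma;\pi_*(T/2)\big)\to H^2(\Gamma;\F).$$
By Lemma \ref{point}, $\lambda$ is computed on cochains by evaluating the $v_i$ on $\Phi$, and the $t_i$ on the automorphisms given by the elements of $\Gamma$.

\begin{proposition}\label{detect}
Let $w\geq64$, and let $x\in H^2(C)$ have weight $w$. If $\lambda(x)=0$, then $x$ is represented by a cocycle in $IC$.
\end{proposition}
\begin{proof}
Represent $x$ by $\epsilon\xi+x'$ as in Corollary \ref{rep}. Since $v_1,\dots,v_7$ vanish on $\Phi$, we have $\lambda(x)=\epsilon\lambda(\xi)$. So it suffices to show that $\lambda(\xi)\neq0$.

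We have $\lambda(\xi)=a\cup a$, where $a:\Gamma\to\F$ is the homomorphism $t_1^{w/2}$. By \eqref{lead} for $H=G$, the value $a(\gamma)$ is non-zero. Let $\alpha,\beta\in H^1(\Gamma;\F_2)$ be the basis dual to $\gamma,\sigma$. Then
$$a\cup a=a(\gamma)^2\alpha^2+a(\sigma)^2\beta^2 .$$
The square of a class in $H^1(\Gamma;\F_2)$ is its Bockstein, so it vanishes exactly when the class lifts to $\Z/4$. The class $\beta$ lifts. The class $\alpha$ does not, because $\gamma$ has order $2$ in the abelianization of $\Gamma$. Hence $a\cup a=a(\gamma)^2\alpha^2\neq0$.
\end{proof}

The restriction of $\alpha$ to $G$ does lift to $\Z/4$. This is why the cyclic group alone does not detect $\xi$ here.

\begin{theorem}\label{moore}
For $k\geq13$, every element of $\pi_m(S^0/2)$ has Adams filtration at least $3$. In particular, $h_{k-1}^2$ supports a differential in the Adams spectral sequence of $S^0/2$.
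\end{theorem}
\begin{proof}
Let $\theta\in\pi_m(S^0/2)$. By Theorem \ref{gap2}, its image in $\pi_m((T/2)^{h\Gamma})$ is zero, and hence so is its image in $\pi_m(T/2)$. The ring $\pi_*(T/2)$ is a localization of a polynomial ring over $MU_*/2$, and it is non-zero by Lemma \ref{point}. So it contains the domain $MU_*/2$, and the $MU$-Hurewicz image of $\theta$ vanishes. The Adams--Novikov $1$-line is zero in even stems. Therefore $\theta$ has Adams--Novikov filtration at least $2$, and is represented by a class $x\in H^2(C)$ of weight $(m+2)/2=w$, which may be zero.

The image of $x$ in $H^2(\Gamma;\pi_{m+2}(T/2))$ represents the zero homotopy class, so it is a boundary. The only differential that could hit it starts at $H^0(\Gamma;\pi_{m+1}(T/2))$, which is zero. Hence $\lambda(x)=0$, and $x$ is represented in $IC$ by Proposition \ref{detect}.

The Thom map $BP\to H\F_2$ induces a map to the Adams spectral sequence of $S^0/2$. On cobar complexes it kills $IC$. So $\theta$ is represented by zero on the Adams $2$-line, and has filtration at least $3$.

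Finally, $h_{k-1}^2$ is not divisible by $h_0$, so it is non-zero in the $E_2$-term for $S^0/2$. It is not a boundary, since the $0$-line vanishes in positive stems. It therefore supports a differential.
\end{proof}

\begin{theorem}\label{split}
Let $n=2^k-3$ with $k\geq13$. Then $\Sigma_K\notin I_c(K^n)=2\Theta_n$, and $\Theta_n\cong\Z/2\oplus\coker J_n$.
\end{theorem}
\begin{proof}
The first assertion follows from Lemma \ref{klein} and Theorems \ref{reduce} and \ref{moore}. Thus $\Sigma_K$ is non-zero in the $\F_2$-vector space $\Theta_n/2\Theta_n$. A linear form that is non-zero on it gives a retraction of $\Theta_n$ onto $bP_{n+1}\cong\Z/2$.
\end{proof}

\begin{corollary}\label{all}
The sequence \eqref{KM} splits for all $n\geq5$, except possibly for $n=2^k-3$ with $8\leq k\leq12$.
\end{corollary}
\begin{proof}
For even $n$, and for $n=2^k-3$ with $k\leq7$, we have $bP_{n+1}=0$. For odd $n$ not of the form $2^k-3$ the result is Brumfiel's. The remaining cases are covered by Theorem \ref{split}.
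\end{proof}

\begin{remark}\label{five}
The restriction $k\geq13$ comes from the period $2^{13}$. Section \ref{gap} works equally for $C_8$, with period $2^8$ and a formal group of height $4$. However, at height $4$ the proof of Proposition \ref{detect} would require control of the filtrations $d\leq w/15$, whereas Theorem \ref{vanish} covers only $d<w/32$. We have not proved the height $4$ form of Proposition \ref{detect}. This purely algebraic statement, in the weights $2^7,\dots,2^{11}$, would remove the five exceptions.
\end{remark}

\end{document}
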